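\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{cstr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}\newcommand{\BI}{\mathbb I}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BS}{\mathbb S}
\newcommand{\BW}{\mathbb W}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}\newcommand{\CK}{\mathcal K}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}
\newcommand{\bK}{\overline{\mathcal K}}\newcommand{\bM}{\overline M}
\newcommand{\sT}{\mathsf T}\newcommand{\e}{\epsilon}
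\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lb}{\llbracket}\newcommand{\rb}{\rrbracket}
\newcommand{\lp}{(\!(}\newcommand{\rp}{)\!)}

\title{Hecke eigenspaces in Morava $E$-theory of height $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be Morava $E$-theory of height 2 at any prime $p$, and let $k\ge1$. We determine the eigenspaces of the Hecke operator $T_p$ on $\pi_{2k}E$ as representations of the Morava stabilizer group. Every $p$-adic integer is an eigenvalue. Each eigenspace is finitely generated over the Iwasawa algebra, and is rationally irreducible except at two eigenvalues. The completed Hecke algebra is the full commutant of the stabilizer group. It follows that Eisenstein series and the modular discriminant generate the kernels of Rezk's logarithm that contain them, up to constants and bounded torsion. The duals of the eigenspaces are admissible Banach representations, and we embed them in Serre's space of $p$-adic quaternionic forms.
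\end{abstract}

\maketitle

\section{Introduction}

Hecke operators became cohomology operations in the work of Baker \cite{Baker} and Ando \cite{Ando}. On Morava $E$-theory they are built from power operations, and Rezk expressed his logarithm on the spectrum of units in terms of them \cite{log}. At height 2, modular forms give elements in the kernel of this logarithm. In positive degrees these are the Eisenstein series, on which the string orientation of Ando, Hopkins, and Rezk rests \cite{AHR}. In degree zero, Zhu found elements that come from the discriminant $\Delta$ \cite{Zhu}. These results leave open how much of the kernel modular forms account for. More generally, they leave open what the eigenspaces of the Hecke operator are.

The homotopy groups of $E$ also carry the action of the Morava stabilizer group $\BG$, whose cohomology is the input for computing the $K(2)$-local sphere. Formulas for this action are available but complicated \cite{DH,GH,Salch}. Its invariant ideals, the subject of a conjecture of Chai \cite{Chai}, were recently classified up to radical \cite{OpenAI,Ma}. Kohlhaase began its study from the viewpoint of Iwasawa theory \cite{Kohlhaase} (see also \cite{Sheth}).

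In this paper, we show that at height 2 the Hecke operator $T=T_p$ cuts irreducible representations out of this action. Let $p$ be any prime, let $E$ be the $E$-theory of the Honda formal group over $\BF_{p^2}$, and let $k\ge1$. Given an integer $a$ in a finite extension of $\BQ_p$, write $M_{k,a}$ for the $a$-eigenspace of $T$ on $\pi_{2k}E$, with scalars extended. We prove the following.
\begin{itemize}
\item $M_{k,a}$ is a finitely generated module over the Iwasawa algebra of $\BG$. In fact it has rank 4 over the Iwasawa algebra of one explicit copy of $\BZ_p$ in $\BG$. Distinct eigenvalues give non-isomorphic modules (Theorem \ref{thm:fg}).
\item Every continuous $\BG$-equivariant endomorphism of $\pi_{2k}E$ is a convergent power series in $T$ (Theorem \ref{thm:comm}).
\item $M_{k,a}[1/p]$ is irreducible unless $a^2=(p+1)^2p^{k-2}$. In that case it has exactly one nonzero proper submodule, of codimension $k-1$ (Theorem \ref{thm:irr}).
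\end{itemize}

Section \ref{sec:log} deduces converses to the results of Ando--Hopkins--Rezk and of Zhu. For even $k\ge4$, the $\BG$-orbit of the single Eisenstein series $\mathcal E_k$ generates the kernel of the logarithm on $\pi_{2k}$, up to bounded torsion. On $\pi_0$, the kernel is generated in the same sense by $\BZ_p^\times$ and the ratios $g\Delta/\Delta$ with $g\in\BG$. This is Theorem \ref{thm:log}.

Section \ref{sec:quat} turns to number theory. The group $\BG$ is $D^\times/p^{\BZ}$, where $D$ is the quaternion division algebra over $\BQ_p$, and the duals of our eigenspaces are admissible Banach representations of $D^\times$. Such representations are the subject of the $p$-adic Jacquet--Langlands correspondence, where they are defined through \'etale cohomology \cite{Scholze}. Their finite length, and irreducibility modulo a finite-dimensional part, have been proved for $p\ge5$ under genericity hypotheses \cite{HW,LW,Xiao}. Li, Su, and Wu describe their locally analytic vectors, for de Rham parameters of global origin, by coherent cohomology of the Lubin--Tate tower \cite{LSW}. We show that $E$-theory gives admissible completions of the latter representations in the spherical case, and that these embed in the Hecke eigenspaces of Serre's $p$-adic quaternionic forms (Theorem \ref{thm:quat} and Remark \ref{rmk:LSW}).

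The proofs use neither Galois representations nor the $p$-adic Langlands correspondence. The main step, in Section \ref{sec:modp}, is a study of the kernel of Atkin's operator $U$ modulo $p$ near a supersingular point. Its numerical input is a formula of Keating \cite{Keating}. The overall strategy is borrowed from the theory of $(\varphi,\Gamma)$-modules, where the invertibility of $\gamma-1$ on the kernel of $\psi$ leads to finiteness and to overconvergence \cite{CC,Herr}.

\subsection{Conventions}

Throughout, $p$ is a prime and $k\ge1$ is an integer. We use the following symbols.
\begin{center}
\begin{tabular}{ll}
$\BW$, $\sigma$ & the Witt vectors of $\BF_{p^2}$, and their Frobenius\\
$G_0$ & the Honda formal group of height 2 over $\BF_{p^2}$\\
$\CO_D$ & $\operatorname{End}G_0=\BW\langle S\rangle/(S^2-p,\ Sc-c^\sigma S)$\\
$\BS$, $\BG$ & $\CO_D^\times$ and $\CO_D^\times\rtimes\operatorname{Gal}(\BF_{p^2}/\BF_p)$\\
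$\zeta$ & a root of unity of order $p^2-1$ in $\BW^\times\subset\BS$\\
$\gamma$, $y$ & $\gamma=1+S\in\BS$, and $y=[\gamma]-1\in\BZ_p\lb\BG\rb$\\
$L$, $\CO$, $\varpi$, $\BF$ & a finite extension of $\BQ_p$, its integers, a uniformizer, its residue field\\
$M_k$ & $\CO\otimes_{\BZ_p}\pi_{2k}E$, a compact $\CO\lb\BG\rb$-module\\
$M_{k,a}$ & the kernel of $T-a$ on $M_k$, for $a\in\CO$
\end{tabular}
\end{center}
All operators are extended $\CO$-linearly. Our theorems descend along finite Galois extensions of $L$, so in the proofs we assume that $L$ contains $\BW$ and $\sqrt p$. Then $\CO\otimes_{\BZ_p}\BW=\CO\times\CO$, and $M_k$ splits into two \emph{components}. They are preserved by $\BS$ and exchanged by $\sigma$.

\section{From power operations to the Igusa curve}

In this section we recall the Hecke operator and its decomposition over the ordinary locus. Apart from Lemma \ref{lem:inj}, the material is standard.

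\subsection{The topological Hecke operator}

Let $G$ be the universal deformation of $G_0$ over $E^0=\BW\lb h\rb$. Let $\omega=\pi_2E$ be its module of invariant differentials, so that $\pi_{2k}E=\omega^k$. We fix a generator $\omega_0$, and choose $h$ so that $h\omega_0^{p-1}$ lifts the Hasse invariant.

Let $A$ be the quotient of $E^0(B\Sigma_p)$ by the transfer ideal. It classifies subgroups $H\subset G$ of order $p$, and is free of rank $p+1$ over $E^0$ \cite{Str}. By the Serre--Tate theorem it is a completed local ring of the modular curve of level $\Gamma_0(p)$, so $A\cong\BW\lb x_1,x_2\rb/(x_1x_2-p)$ \cite{DR}. The total power operation on $\omega^k=\widetilde E^0(S^{2k})$ is
\[
\psi^p\colon\omega^k\to A\otimes_{E^0}\omega^k,\qquad f\mapsto\phi^*f(G/H),
\]
where $\phi\colon G\to G/H$ is the universal isogeny, viewed as a deformation of Frobenius \cite{AHS}. The Hecke operator is
\[
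T=\tfrac1p\operatorname{Tr}_{A/E^0}\circ\,\psi^p
\]
(see \cite[1.12]{log} and \cite[Section 3.2]{Zhu}). It is $\sigma$-semilinear and commutes with $\BG$.

\begin{cstr}\label{cstr:beta}
Let $N$ be prime to $p$. Consider triples $x=(C,Z,\iota)$, where $C$ is a supersingular elliptic curve over $\overline\BF_p$, $Z\subset C$ is cyclic of order $N$, and $\iota\colon\widehat C\cong G_0$. Each triple descends to the model of $C$ over $\BF_{p^2}$ whose Frobenius is $[p]$. The Serre--Tate theorem deforms this model to an elliptic curve over $E^0$ with formal group $G$. Evaluation on it gives an injection $\beta_x$ from modular forms of weight $k$ and level $\Gamma_0(N)$ over $\CO$ into $M_k$. Comparing with the modular definition of $T_p$ \cite[1.11]{Katz}, we have $\beta_x\circ T_p=T\circ\beta_x$.
\end{cstr}

Let $R$ be the $p$-completion of $E^0[h^{-1}]$, and put $\widehat\omega^k=R\otimes_{E^0}\omega^k$. We have $R\otimes_{E^0}A=R\times R'$. The first factor classifies the canonical subgroup, and $R'$, of rank $p$, classifies the others. As in \cite[Chapter 3]{Katz}, there are continuous operators $U$ and $V$ on $\widehat\omega^k$, commuting with $\BG$, such that the first component of $\psi^p$ is $p^kV$ and the trace of the second is $pU$. A noncanonical isogeny followed by a canonical one is multiplication by $p$, which is the $p^2$-Frobenius of $G_0$. Hence
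\begin{equation}\label{psiV}
\psi^p(Vf)=(p^kV^2f,\ 1\otimes f).
\end{equation}
All of this also holds in weight 0. In particular,
\begin{equation}\label{UV}
UV=1\qquad\text{and}\qquad T=U+p^{k-1}V,
\end{equation}
so $T$ preserves $\omega^k$ for $k\ge1$. Let $\CK$ be the kernel of $U$ on $\CO\otimes_{\BZ_p}\widehat\omega^k$. The operator
\[
\e=1-VU
\]
is a $\BG$-equivariant projection onto $\CK$.

\begin{lem}\label{lem:inj}
The map $\e\colon M_k\to\CK$ is injective.
\end{lem}

\begin{proof}
Since $\e$ preserves components, let $f$ lie in one component and satisfy $\e f=0$. Then $f=Vf_1$ with $f_1=Uf$. Trivialize $\omega$ by $\omega_0$. By \eqref{psiV}, the characteristic polynomial of $\psi^pf\in\CO\otimes_\BW A$ over $\CO\lb h\rb$ is $(X-p^kVf)(X-f_1)^p$. As $\CO\otimes_\BW A$ is a domain, this is a power of an irreducible polynomial, so all its roots have the same multiplicity. Thus $f_1=p^kVf$. Then $f=p^kV^2f$, and so $f=0$.
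\end{proof}

\subsection{Reduction modulo $p$}

Let $\BI=\BF_{p^2}\lp s\rp$ with $s^{p-1}=h$, and let $v$ be its $s$-adic valuation. This is the completed function field of the Igusa curve at a supersingular point. The differential $s\omega_0$ is a root of the Hasse invariant. We let $\BG$ act on $\BI$ so as to fix it. Division by $(s\omega_0)^k$ gives equivariant identifications
\[
\omega^k/p=s^{-k}\BF_{p^2}\lb h\rb\ \subset\ \widehat\omega^k/p=s^{-k}\BF_{p^2}\lp h\rp\ \subset\ \BI.
\]
The diamond operators $\langle z\rangle\colon s\mapsto zs$, for $z\in\BF_p^\times$, commute with $\BG$, and $\widehat\omega^k/p$ is their $z^{-k}$-eigenspace.

Let $\eta$ be the Kodaira--Spencer image of $(s\omega_0)^2$. It is a unit multiple of $s^2dh$, so $\eta=b\,ds$ with $v(b)=p$. On the Igusa curve it has the expansion $dq/q$ at a cusp (see \cite[\S5]{Gross}). Writing $\mathcal C$ for the Cartier operator, we read off from $q$-expansions that
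\[
Vx=x^p,\qquad (Ux)\,\eta=\mathcal C(x\eta),\qquad\mathcal C\eta=\eta.
\]
These identities extend to $\BI$ by continuity. If $g\in\BG$ and $g\eta=c\eta$, then $U(cx)=cU(x)=U(c^px)$ for all $x$, because $g$ commutes with $U$ and $\mathcal C$. Hence $c\in\BF_p^\times$. In particular the pro-$p$ group $1+S\CO_D$ fixes $\eta$.

Since $\eta$ is regular and fixed by $\mathcal C$, we have $\eta=dt/t$ for some $t\in1+s\BF_{p^2}\lb s\rb$. Define a derivation $\theta$ by $dx=(\theta x)\eta$. Then
\[
\BI=\bigoplus_{j=0}^{p-1}\BI^p\,t^j,
\]
$\theta$ acts by $j$ on the $j$th summand, and $\ker U$ is the sum of the summands with $j\ne0$. For $x=\sum c_jt^j$ with $c_j\in\BI^p$, put
\[
w(x)=\min_j v(c_j)=\min_{0\le i<p}v(\theta^ix).
\]
The second expression shows that $w$ is $\BG$-invariant. Since $v(\theta x)\ge v(x)-p-1$, it also shows that
\begin{equation}\label{vw}
v(x)-p^2\le w(x)\le v(x).
\end{equation}

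\section{The action of the stabilizer group on the kernel of $U$}\label{sec:modp}

Let $K$ be the kernel of $U$ on $\widehat\omega^k/p$, and write
\[
\bK=\CK/\varpi=\BF\otimes_{\BF_p}K=K_0\oplus K_1
\]
for the decomposition into components. We extend $v$ and $w$ by taking the minimum over the two components. A \emph{lattice} is a compact open $\BG$-stable $\BF$-subspace of $\bK$. In this section we show that $\bK$ is irreducible up to lattices and satisfies Schur's lemma.

\subsection{Symbols}

Let $g\in1+S\CO_D$ be noncentral. Its \emph{level} is the largest $l$ with $g\in\BZ_p+S^l\CO_D$. Put
\[
e(g)=\begin{cases}(p+1)p^m&\text{if }l=2m,\\ 2p^{m+1}&\text{if }l=2m+1.\end{cases}
\]
Keating's theorem \cite[Theorem 1.1]{Keating} (see also \cite{Vollaard}) states that $g$ lifts to an endomorphism of $G$ modulo $(p,h^n)$ if and only if $n\le(e(g)-2)/(p-1)$. Thus this number is the order of $gh-h$ in $\BF_{p^2}\lb h\rb$. Since $gs/s$ is a principal unit whose $(p-1)$st power is $gh/h$, we obtain
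\begin{equation}\label{keating}
v(gs-s)=e(g)-p.
\end{equation}

\begin{lem}\label{lem:symbol}
Suppose that $e=e(g)>2p+2$. Then there is $c\in\BI^p$ with $v(c)=e$ such that
\[
w\big((g-1)x-c\,\theta x\big)>w(x)+e\qquad\text{for all nonzero }x\in\BI.
\]
Consequently $g-1$ is bijective on $K$, and raises $w$ by exactly $e$ there.
\end{lem}

\begin{proof}
Put $\delta=gs-s$ and $n=v(\delta)=e-p$. A prime denotes $d/ds$, and $O(m)$ denotes an element of valuation at least $m$. Taylor's formula gives
\[
gx=x+\delta x'+O\big(v(x)+2n-2\big).
\]
The equation $g\eta=\eta$ reads $g(b)(1+\delta')=b$, so $(\delta b)'=O(p+2n-2)$. Let $c$ be the part of $\delta b$ with exponents divisible by $p$. Then $\delta b=c+O(p+2n-1)$, and $v(c)=n+p=e$. Since $\delta x'=\delta b\,\theta x$, we get
\[
(g-1)x-c\,\theta x=O\big(v(x)+2n-2\big).
\]
By hypothesis $2n-2>e$. The operator on the left commutes with $\theta$, so the same estimate holds for $w$. Finally, $c\,\theta$ is bijective on $\ker U\subset\BI$ and raises $w$ by exactly $e$. Hence the same is true of $g-1$, which preserves the eigenspaces of the diamond operators.
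\end{proof}

Let $\gr$ denote the associated graded for $w$. The lemma says that $g-1$ induces on $\gr K$ a bijection of degree $e$, which is a nonzero constant times $s^e\theta$. We call it the \emph{symbol} of $g-1$. The lemma applies in all levels $l\ge3$, and in level 2 if $p$ is odd.

The space $\gr\BI$ has basis $s^{pn}t^j$, with $n\in\BZ$ and $j\in\BF_p$. As $\langle z\rangle\eta=z^2\eta$, we have $\langle z\rangle(s^{pn}t^j)=z^ns^{pn}t^{z^2j}$ in $\gr\BI$. This determines $\gr K$ as a vector space over $\BF_{p^2}$.
\begin{itemize}
\item If $p$ is odd, then $\gr K=Y^+\oplus Y^-$, where $\theta^{(p-1)/2}=\pm1$ on $Y^\pm$. Each of $Y^\pm$ has dimension 1 in the degrees $pn$ with $n\equiv k\bmod2$, and is zero in the other degrees.
\item If $p=2$, then $\gr K$ has dimension 1 in each even degree and is zero in odd degrees.
\end{itemize}
In both cases, any $2p$ consecutive degrees contribute dimension 2.

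The coefficient of $S$ in $\gamma^p$ is $\sum_{j\text{ odd}}\binom pjp^{(j-1)/2}$, which is divisible by $p$ exactly once. So $\gamma^p$ has level 3, and $y^p=[\gamma^p]-1$ is bijective on $\bK$ and raises $w$ by $2p^2$. Counting dimensions, we find that
\begin{equation}\label{rank}
\dim_{\BF\lp y\rp}\bK=4\qquad\text{and}\qquad w(x)\le w(yx)\le w(x)+2p^2\quad(x\in\bK).
\end{equation}

\subsection{Invariant subspaces and endomorphisms}

\begin{prop}\label{prop:open}
Every nonzero closed $\BG$-stable $\BF$-subspace $X\subset\bK$ is open.
\end{prop}

\begin{proof}
It suffices to show that $\gr X=\gr\bK$ in all large degrees. Note that $\gr X$ is stable under $\BG$ and under all symbols.

Let $\Sigma$ be the symbol of $\gamma^p-1$, a multiple of $s^{2p^2}\theta$. The element $\zeta$ acts on the cotangent line of $G_0$ by a generator of $\BF_{p^2}^\times$. So $\zeta s\equiv\lambda s\bmod s^2$ for a generator $\lambda$, and $\zeta\eta=\lambda^{p+1}\eta$. It follows that $\zeta\Sigma\zeta^{-1}=\lambda^{1-p}\Sigma$ on $\gr K$. As $\lambda^{1-p}\notin\BF_p$, this constant acts on $K_0$ and $K_1$ by different scalars. Hence $\gr X$ meets $\gr K_0$ or $\gr K_1$ nontrivially. Since $\sigma$ exchanges the two, $X_0=\gr X\cap\gr K_0$ is nonzero, and it suffices to show that $X_0=\gr K_0$ in large degrees.

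Let $p$ be odd. The element $1+p\zeta$ has level 2 and gives a symbol $\Sigma'$, a multiple of $s^{p(p+1)}\theta$. Up to a nonzero constant,
\[
\Sigma^{(p+1)/2}=\theta^{(p-1)/2}\,\Sigma'^{\,p}.
\]
Therefore $X_0$ meets $Y^+$ or $Y^-$ nontrivially. It meets both, because $\lambda^{p+1}$ is not a square in $\BF_p$ and so $\zeta$ exchanges them. The degrees of $\Sigma$ and $\Sigma'$ are $2p$ times the coprime integers $p$ and $(p+1)/2$. Thus $X_0$ contains both $Y^+$ and $Y^-$ in large degrees.

Let $p=2$. For nonzero $x\in K$ we have $x'=bx$, so the least odd exponent in $x$ is $n(x)=w(x)+3$. This number does not depend on the uniformizer, and we use it to index the degrees. The symbols given by $\gamma^2$ and $1+4\zeta$ have degrees 8 and 12. So it suffices to show that both odd classes modulo 4 occur among the values of $n$ on $X_0$.

Suppose that $g\in1+S\CO_D$ acts on $\BI$ as an involution, with $v(gs-s)=r+1$ and $r$ odd. By Artin--Schreier theory, $gz=z+1$ for some $z$ of valuation $-r$. Write $z^{-1}=cu^r$, with $c$ a constant and $u$ a uniformizer. Then $g(u^n)=u^n(1+cu^r)^{-n/r}$. Hence $g-1$ raises $n(x)$ by at least $2r$, and induces an operator of degree $2r$ on $\gr K$. This operator is nonzero in the degree indexed by $n$ if $\binom{-n/r}{2}$ is odd, that is, if $n\equiv r\bmod4$.

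The center of $\BS$ acts trivially on $\BI=\BF_4\lp h\rp$. So we may take for $g$ a square root of $-1$, which has level 1, or the square root $1+2\zeta$ of $-3$, which has level 2. By \eqref{keating} they have $r=1$ and $r=3$. The first moves the class $1\bmod4$ to the class 3, and the second moves 3 to 1.
\end{proof}

\begin{prop}\label{prop:schur}
Let $\Lambda$ be a lattice. Every continuous $\BF$-linear $\BG$-map $\varphi\colon\Lambda\to\bK$ is multiplication by an element of $\BF$.
\end{prop}

\begin{proof}
By \eqref{rank}, $\varphi$ extends to an $\BF\lp y\rp$-linear endomorphism of $\bK$. If $\varphi\ne0$, it is injective by Proposition \ref{prop:open}. It is then bijective, and its inverse is equivariant on the lattice $\varphi(\Lambda)$.

Suppose that $\varphi$ is not a scalar. We enlarge $\BF$, and if necessary replace $\varphi$ by $\varphi^{-1}$ or by $\varphi-c$ with $c\in\BF$. In this way we arrange that $\varphi$ is bijective and has an eigenvalue of positive $y$-adic valuation. Put
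\[
X=\{x\in\Lambda:\varphi^nx\in\Lambda\text{ for all }n\ge0,\text{ and }\varphi^nx\to0\}.
\]
This space is $\BG$-stable, and it is compact and open in the part of $\bK$ where $\varphi$ has positive slope. So it is a nonzero finite free $\BF\lb\varphi\rb$-module. We obtain a continuous finite-dimensional representation $\rho$ of $\BS$ over the local field $F=\BF\lp\varphi\rp$.

Choose a uniform open subgroup $P\subset1+S^3\CO_D$. The $p^m$th powers in $P$ form a normal subgroup $P_m$. After shrinking $P$, all the $\rho(P_m)$ have the same $F$-span. After a finite extension of $F$, each composition factor $\tau$ of $\rho|_P$ is absolutely irreducible. Then $\tau(P_m)$ spans $\operatorname{End}_F(\tau)$, and its traces lie in $F^{p^m}$. The trace form is nondegenerate, so the $F^{p^m}$-span of $\tau(P_m)$ is an $F^{p^m}$-form of $\operatorname{End}_F(\tau)$. This form is normalized by $\tau(P)$.

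Hence, for $g\in P$, the characteristic polynomial of conjugation by $\tau(g)$ has coefficients in the finite field $\bigcap_mF^{p^m}$. Its roots are roots of unity whose $p^n$th powers tend to 1, so they equal 1. By Kolchin's theorem $\tau(P)$ is nilpotent. Thus $\rho(P)$ is solvable.

By Lemma \ref{lem:symbol}, the kernel of $\rho|_P$ is central. So $P$ is solvable, which is false because its Lie algebra is $D$.
\end{proof}

\section{Eigenspaces as Iwasawa modules}

We now transfer the results of Section \ref{sec:modp} to $M_k$ along $\e$. Write $\bM=M_k/\varpi$, fix $a\in\CO$, and let $Z$ be the kernel of $T-a$ on $\bM$. A superscript $>n$ denotes the subspace where $v>n$.

\begin{lem}\label{lem:Z}
\mbox{}
\begin{enumerate}[\rm(i)]
\item For $n\ge0$ we have $(T-a)\bM^{>pn}\supset\bM^{>n}$.
\item The map $\e$ restricts to a bijection $Z^{>0}\to\bK^{>0}$ that preserves $v$.
\item The cokernel of $T-a$ on $M_k$ is finitely generated over $\CO$. The map $\e\colon M_{k,a}/\varpi\to\bK$ has finite kernel, and its image is a lattice.
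\end{enumerate}
\end{lem}

\begin{proof}
Put $J=1-aV+p^{k-1}V^2$. By \eqref{UV},
\[
(T-a)V=J,\qquad UJ=T-a,\qquad\e J=\e.
\]
Every element of $\BF\otimes\widehat\omega^k$ with $v>0$ lies in $\bM$, and $v(Vx)=p\,v(x)$. So $J$ is a bijection of $\bM^{>0}$ that preserves $v$. The first identity now gives (i). The second shows that $J$ maps $Z^{>0}$ onto $\bK^{>0}$, and the third that $J=\e$ on $Z$. This is (ii).

By (i) and Nakayama's lemma for compact modules, the cokernel $C$ of $T-a$ is finitely generated. There is an exact sequence $0\to M_{k,a}/\varpi\to Z\to C[\varpi]\to0$, and $Z^{>0}$ has finite index in $Z$. So (iii) follows from (ii).
\end{proof}

\begin{thm}\label{thm:fg}
Let $k\ge1$ and $a\in\CO$.
\begin{enumerate}[\rm(i)]
\item $M_{k,a}$ is a finitely generated torsion-free $\CO\lb y\rb$-module of rank $4$. In particular it is nonzero, and finitely generated over $\CO\lb\BG\rb$.
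\item Every $\CO\lb\BG\rb$-linear map $M_{k,a}\to M_k$ is a scalar multiple of the inclusion.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lem:Z}(iii) and \eqref{rank}, $M_{k,a}/\varpi$ is finitely generated of rank 4 over $\BF\lb y\rb$. Since $M_{k,a}$ is compact and has no $\varpi$-torsion, it is finitely generated of rank 4 over $\CO\lb y\rb$. A distinguished polynomial in $y$ is injective on $\bK$, hence on $\CK$, hence on $M_k$ by Lemma \ref{lem:inj}. Thus all of $M_k$ is torsion-free over $\CO\lb y\rb$. This proves (i).

Give $\CK$ the inverse limit of the $h$-adic topologies on $\CK/\varpi^n$. Let $\chi\colon M_{k,a}\to\CK$ be continuous, $\CO$-linear, and equivariant. Its reduction modulo $\varpi$ kills the finite kernel in Lemma \ref{lem:Z}(iii), since $\bK$ has no $y$-torsion. By Proposition \ref{prop:schur}, $\chi=c_0\e+\varpi\chi_1$, where $c_0\in\CO$ and $\chi_1$ is another such map. Iterating, we get $\chi=c\e$ with $c\in\CO$. Given a map $\varphi$ as in (ii), apply this to $\chi=\e\varphi$. Lemma \ref{lem:inj} yields $\varphi=c$.
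\end{proof}

\begin{thm}\label{thm:comm}
For $k\ge1$, the ring of continuous additive $\BG$-equivariant endomorphisms of $\pi_{2k}E$ is the $p$-completed polynomial ring $\BZ_p[T]^\wedge_p$.
\end{thm}

\begin{proof}
This ring acts faithfully, since every $a\in\BZ_p$ is an eigenvalue. By a $\BZ_p$-linear retraction $\CO\to\BZ_p$, it suffices to prove the analogous statement for $M_k$. By the iteration in the previous proof, it then suffices to show that each continuous $\BF$-linear equivariant map $\chi\colon\bM\to\bK$ equals $\e Q(T)$ for a polynomial $Q$.

Put $\Lambda=\bK^{>0}\subset\bM$. By Proposition \ref{prop:schur}, $\chi V^i$ is a scalar on $\Lambda$. This scalar is zero for large $i$, because $V^i\to0$ on $\Lambda$. By \eqref{UV}, the scalar $\e T^jV^i|_\Lambda$ is 1 for $i=j$ and 0 for $i>j$. After subtracting some $\e Q(T)$, we may therefore assume that $\chi$ kills every $V^i\Lambda$. We claim that $\chi=0$.

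Let $f\in\bM$. We have $v(Ux)\ge w(x)/p$ and $w(\e x)\ge w(x)$. So by \eqref{vw} the elements $\e U^if$, $i\ge0$, lie in one lattice. Choose $n$ so that $f_1=y^nf$ satisfies $\e U^if_1\in\Lambda$ for all $i$. The element
\[
f_2=f_1-\sum_{i\ge0}V^i\e U^if_1=\lim_{r\to\infty}V^rU^rf_1
\]
lies in the image of every power of $V$. Hence it is a constant series in $s$, and $yf_2=0$. Thus $y^{n+1}\chi(f)=y\chi(f_2)=0$, and so $\chi(f)=0$.
\end{proof}

\section{Irreducibility and the period map}

The goal of this section is the following theorem.

\begin{thm}\label{thm:irr}
Let $k\ge1$ and $a\in\CO$. If $a^2\ne(p+1)^2p^{k-2}$, then $M_{k,a}[1/p]$ is a simple module over $\CO\lb\BG\rb[1/p]$. If $a^2=(p+1)^2p^{k-2}$, it has exactly one nonzero proper submodule, and this has codimension $k-1$.
\end{thm}

The proof has three steps. Reduction modulo $\varpi$ shows that proper quotients are finite-dimensional. The functionals that define such a quotient are then shown to overconverge. This lets us find them by a calculation with differential operators on $\BP^1$.

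\begin{lem}\label{lem:codim}
Every nonzero submodule $X\subset M_{k,a}[1/p]$ has finite codimension.
\end{lem}

\begin{proof}
By Theorem \ref{thm:fg}, $X^\circ=X\cap M_{k,a}$ is finitely generated and torsion-free over $\CO\lb y\rb$. So $X^\circ/\varpi$ is an infinite closed subspace of $M_{k,a}/\varpi$. By Lemma \ref{lem:Z}(iii) and Proposition \ref{prop:open}, it has finite index. Hence $M_{k,a}/X^\circ$ is finitely generated over $\CO$.
\end{proof}

\subsection{Overconvergent functionals}

Let $N_k$ be the module of continuous $\CO$-linear maps $M_k\to\CO$, on which $T$ and $y$ act by transposition. By Lemma \ref{lem:Z}(iii), the kernel of $T-a$ on $N_k$ has finite rank, and its cokernel has finite torsion. The continuous dual of $M_{k,a}[1/p]$ is the Banach representation
\[
\Pi_{k,a}=N_k[1/p]/(T-a).
\]
By Lemma \ref{lem:codim}, nonzero submodules of $M_{k,a}[1/p]$ correspond to finite-dimensional subrepresentations of $\Pi_{k,a}$.

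For a functional $\xi$ on $M_k$ or $\bM$, let $\deg\xi$ be the least $n\ge0$ such that $\xi$ kills the multiples of $h^n$. For $\xi\in N_k$, let $\deg_j\xi$ be the degree of $\xi$ modulo $\varpi^j$, which is finite. Call $\xi$ \emph{overconvergent} if $\deg_j\xi$ grows at most linearly in $j$. Let $N_k^\dagger\subset N_k[1/p]$ be the $L$-span of these functionals.

For $\xi\in N_k/\varpi$, let $\deg[\xi]$ be the least degree in the class of $\xi$ modulo $T-a$. By duality, this is the least $n$ such that $\xi$ kills $Z\cap h^n\bM$.

\begin{lem}\label{lem:est}
There is a constant $C$ such that, for all $\xi\in N_k$ and $j,r\ge1$,
\begin{equation}\label{upper}
\deg_j(y^r\xi)\le\deg\xi+Cj,\qquad\deg_j\big((T-a)\xi\big)\le p\deg\xi+Cj,
\end{equation}
and, for all $\xi\in N_k/\varpi$,
\begin{equation}\label{lower}
\deg[\xi]\le\deg[y\xi]+C,\qquad p\deg\xi\le\deg\big((T-a)\xi\big)+C.
\end{equation}
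\end{lem}

\begin{proof}
The first bound in \eqref{upper} holds because $\BG$ preserves $(p,h)^nM_k$.

For the second, put $\tilde h=\psi^p(h)\in A$. Modulo $p$, its component in $R$ is $h^p$, and its component in $R'$ is a $p$th root of $h$ by \eqref{psiV}. So its characteristic polynomial is congruent to $(X-h^p)(X^p-h)$. Give $\tilde h$, $h$, $p$ the weights $1$, $p$, $p+1$. The characteristic equation expresses $\tilde h^{p+1}$ through lower powers of $\tilde h$, by terms of weight at least $p+1$. Hence $\tilde h^n=\sum_{i=0}^pc_i\tilde h^i$, where each $c_i\in E^0$ has weight at least $n-p$. Since $T(h^nf)=\sum_ic_iT(h^if)$, we get $\deg_j(T\xi)\le p\deg\xi+(p+1)j+p$.

By Lemma \ref{lem:Z}(ii), \eqref{vw}, and \eqref{rank}, we have $Z\cap h^{n+C}\bM\subset y(Z\cap h^n\bM)$ for all $n\ge0$ once $C$ is large. This gives the first bound in \eqref{lower}. The second is dual to Lemma \ref{lem:Z}(i).
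\end{proof}

\begin{prop}\label{prop:dagger}
The map $N_k^\dagger/(T-a)\to\Pi_{k,a}$ is injective. Its image contains every locally analytic vector.
\end{prop}

\begin{proof}
We begin with the second claim. Let $\Pi^\circ$ be the image of $N_k$ in $\Pi_{k,a}$. If a vector $\xi$ is locally analytic, then $y^n\xi$ tends to zero geometrically, by Amice's theorem on Mahler coefficients. After scaling $\xi$, there is an $r$ with $y^{ri}\xi\in\varpi^i\Pi^\circ$ for all $i\ge0$. Let $\mathcal S\subset N_k$ be the preimage of the set of all vectors with this property. The torsion of $N_k/(T-a)$ is finite, so it is killed by a power of $y$. After increasing $r$, with $\mathcal S$ unchanged, we thus have
\[
y^r\mathcal S\subset\varpi\mathcal S+(T-a)N_k.
\]

By successive approximation, every class modulo $(T-a)N_k$ has a \emph{reduced} representative $\xi=\sum_{j\ge0}\varpi^j\xi_j$, meaning that $\deg\xi_j=\deg[\bar\xi_j]$ for all $j$. Here a bar denotes reduction modulo $\varpi$. For each reduced $\xi\in\mathcal S$ we can write
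\[
y^r\xi=\varpi\xi'+(T-a)\nu,
\]
with $\xi'\in\mathcal S$ reduced, and with $\nu=\sum\varpi^j\nu_j$ and $\deg\nu_j=\deg\bar\nu_j$. Let $D_j$ be the supremum of $\deg\xi_j$ and $p\deg\nu_j$ over all such equations. Modulo $\varpi^{j+1}$ we have
\[
\varpi^j\big(y^r\xi_j-(T-a)\nu_j\big)\equiv\sum_{i<j}\varpi^i\big(\varpi\xi_i'-y^r\xi_i+(T-a)\nu_i\big).
\]
By \eqref{upper}, the degree of $y^r\bar\xi_j-(T-a)\bar\nu_j$ is therefore at most
\[
B_j=\max_{i<j}\big(D_i+C(j+1-i)\big),\qquad B_0=0.
\]
The first bound in \eqref{lower} gives $\deg\xi_j\le B_j+rC$. As $y$ does not increase degrees modulo $\varpi$, the second then gives $p\deg\nu_j\le B_j+(r+1)C$. By induction, $D_j\le(r+3)C(j+1)$. So every reduced element of $\mathcal S$ is overconvergent.

For injectivity, suppose that $\mu=(T-a)\nu$ is overconvergent, and expand $\nu$ as before. The same argument gives
\[
p\deg\nu_j\le C+\max\Big(\deg_{j+1}\mu,\ \max_{i<j}\big(p\deg\nu_i+C(j+1-i)\big)\Big).
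\]
Hence $\nu$ is overconvergent.
\end{proof}

\subsection{Finite-dimensional subrepresentations}\label{subsec:period}

Let $\CM$ be the rigid generic fiber of $\operatorname{Spf}(\CO\otimes_{\BZ_p}E^0)$, a union of two open discs. The space $N_k^\dagger$ is the continuous dual of $H^0(\CM,\omega^k)$. The generic fiber of $\operatorname{Spf}(\CO\otimes_{\BZ_p}A)$ has two finite \'etale maps $\pi_1,\pi_2$ to $\CM$, which record $G$ and $G/H$. We use the following properties of the Gross--Hopkins period map (\cite{GH}; see \cite[Chapter 5]{RZ} for its compatibility with isogenies).
\begin{itemize}
\item There is an \'etale map $\Phi\colon\CM\to\BP^1_L$ with $\Phi\pi_1=\Phi\pi_2$. It is equivariant for the map $\BG\to\mathrm{PGL}_2(L)$ given by a splitting of $D$.
\item There is an isomorphism $\omega\cong\Phi^*\CO_{\BP^1}(-1)$. It is equivariant for the elements of $\BS$ of reduced norm 1, and for all of $\BG$ up to scalars. We scale it on the two discs so that $\phi^*\colon\pi_2^*\omega\to\pi_1^*\omega$ is $\sqrt p$ times the tautological identification.
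\item The action of $\BG$ on $N_k^\dagger$ is locally analytic \cite{Kohlhaase,Sheth}. The derived action of $\mathfrak{sl}_2(L)$ is dual to its action on $H^0(\CM,\omega^k)$ by differential operators pulled back from $\BP^1$.
\end{itemize}
In particular, Proposition \ref{prop:dagger} identifies the locally analytic vectors:
\begin{equation}\label{la}
\Pi_{k,a}^{\rm la}=N_k^\dagger/(T-a).
\end{equation}

Write $H(j)=H^0(\CM,\Phi^*\CO_{\BP^1}(j))$, and let $\CN(j)$ be its continuous dual. Thus $N_k^\dagger=\CN(-k)$. The operator $\sT=\pi_{1*}\pi_2^*$ acts on every $H(j)$, and commutes with all differential operators pulled back from $\BP^1$. On $H(-k)$ we have
\[
T=p^{k/2-1}\,\sT.
\]
Put $\alpha=p^{1-k/2}a$. The exceptional case in Theorem \ref{thm:irr} is $\alpha=\pm(p+1)$. It does not occur for $k=1$, because $a$ is integral.

\begin{proof}[Proof of Theorem \ref{thm:irr}]
A finite-dimensional subrepresentation of $\Pi_{k,a}$ lies in \eqref{la}. The Casimir element acts on $\CO_{\BP^1}(-k)$ by $k(k-2)$, and on $\operatorname{Sym}^m$ by $m(m+2)$. So for $k=1$ there is no nonzero finite-dimensional $\mathfrak{sl}_2$-subquotient of $N_k^\dagger$, and we are done. For $k\ge2$, every such subquotient is a sum of copies of $\operatorname{Sym}^{k-2}$. Hence it is killed by $X^{k-1}$ for each nilpotent $X\in\mathfrak{sl}_2(L)$.

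Let $\CB\colon\CO_{\BP^1}(k-2)\to\CO_{\BP^1}(-k)$ be Bol's operator. It is $\mathrm{SL}_2$-invariant, and equals $(d/dz)^{k-1}$ in an affine coordinate $z$. It is the reduced form of the de Rham complex with constant coefficients $H^0(\BP^1,\CO_{\BP^1}(k-2))$. Every one-form on an open disc is exact, so there is an exact sequence
\begin{equation}\label{bol}
0\to\mathcal P\to H(k-2)\xrightarrow{\ \CB\ }H(-k)\to0.
\end{equation}
Here $\mathcal P$ consists of one copy of $H^0(\BP^1,\CO_{\BP^1}(k-2))$ for each disc. On $\mathcal P$, the operator $\sT$ is $p+1$ times the exchange of the two copies. Its eigenvalues are $\pm(p+1)$, each with multiplicity $k-1$.

A nonzero nilpotent $X$ kills a nonzero section $x$ of $\CO_{\BP^1}(1)$. In the chart $x\ne0$, trivialized by $x$, it is a multiple of $d/dz$. Thus, up to a nonzero scalar,
\begin{equation}\label{nilp}
X^{k-1}=\CB\circ x^{2k-2}\quad\text{on }\CO_{\BP^1}(-k).
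\end{equation}
Take a basis $x_1,x_2$ of sections of $\CO_{\BP^1}(1)$. The Koszul complex of $x_1^{2k-2}$ and $x_2^{2k-2}$ splits over the Stein space $\CM$. It gives a $\sT$-equivariant exact sequence
\begin{equation}\label{koszul}
0\to\CN(k-2)\to\CN(-k)^{\oplus2}\to\CN(2-3k)\to0.
\end{equation}

We first show that $T-a$ is injective on $N_k^\dagger$. Its kernel is a finite-dimensional $\mathfrak{sl}_2$-module, so it is killed by all the $X^{k-1}$. By \eqref{nilp} and \eqref{koszul} it is killed by the transpose $\CB^*$, which is injective by \eqref{bol}.

This applies to every weight at least 2 and every integral eigenvalue, and in particular to $(3k-2,\,p^{k-1}a)$. So $\sT-\alpha$ is injective on all three terms of \eqref{koszul}, and that sequence stays exact modulo $\sT-\alpha$. Let $Q$ be the subspace of \eqref{la} killed by all the $X^{k-1}$. It is $\BG$-stable and contains every finite-dimensional subrepresentation. By \eqref{nilp},
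\begin{equation}\label{Q}
Q=\ker\Big(\CB^*\colon\CN(-k)/(\sT-\alpha)\to\CN(k-2)/(\sT-\alpha)\Big).
\end{equation}
The snake lemma for the dual of \eqref{bol} identifies $Q$ with the $\alpha$-eigenspace of $\sT$ on $\mathcal P^*$. So $Q=0$ unless $\alpha=\pm(p+1)$. In that case $Q$ has dimension $k-1$, and is therefore the irreducible module $\operatorname{Sym}^{k-2}$.
\end{proof}

\section{Generators for the kernels of the logarithm}\label{sec:log}

Let $\ell\colon\mathrm{gl}_1E\to E$ be Rezk's logarithm. The power operation for the subgroup $G[p]$ is the identity on $E^0$, and is $p^k$ on $\pi_{2k}E$. So Rezk's formula \cite[Theorem 1.11]{log} becomes
\[
\ell(x)=\frac1p\log\frac{x^{p+1}}{\operatorname{N}_{A/E^0}\psi^p(x)}\quad\text{on }(E^0)^\times,\qquad\ell=1-T+p^{k-1}\quad\text{on }\pi_{2k}E.
\]
Fix one of the maps $\beta_x$ in Construction \ref{cstr:beta}, and use it to view modular forms as elements of $\pi_*E$.

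\begin{thm}\label{thm:log}
Let $p$ be any prime.
\begin{enumerate}[\rm(i)]
\item Let $k\ge1$ with $k\ne2$, and let $f$ be a nonzero element in the kernel of $\ell$ on $\pi_{2k}$. Then there is an $r\ge1$ such that this kernel equals
\[
\{x\in\pi_{2k}E:rx\in\BZ_p\lb\BG\rb f\}.
\]
For even $k\ge4$, we may take for $f$ any nonzero integral multiple of the Eisenstein series $\mathcal E_k$.
\item Let $\mathcal U\subset(E^0)^\times$ be the closed subgroup generated by $\BZ_p^\times$ and the ratios $g\Delta/\Delta$ for $g\in\BG$. Then there is an $r\ge1$ such that the kernel of $\ell$ on $\pi_0$ equals
\[
\{x\in(E^0)^\times:x^r\in\mathcal U\}.
\]
The same holds with the ratios replaced by the $\BG$-orbit of any one element of the kernel that is not in $\BW$.
\end{enumerate}
\end{thm}

\begin{proof}
The target of $\ell$ is torsion-free. So an element is in the kernel as soon as some multiple or power of it is.

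In (i), the kernel is the eigenspace for $a=1+p^{k-1}$, which is the eigenvalue of $T_p$ on $\mathcal E_k$. This value is exceptional only for $k=2$. Now apply Theorems \ref{thm:irr} and \ref{thm:fg}(i).

For (ii), the product expansion of $\Delta$ gives the classical identity
\[
\operatorname{N}_{A/E^0}\psi^p(\Delta)=(-1)^{p-1}p^{12}\Delta^{p+1}
\]
(this is the calculation behind \cite[Section 4]{Zhu}). The same identity holds for $g\Delta$, so $\ell(g\Delta/\Delta)=0$. Not all of these ratios lie in $\BW$. Otherwise $\BW\Delta$ would be a torsion $\BZ_p\lb y\rb$-submodule of $\pi_{24}E$, which the proof of Theorem \ref{thm:fg} excludes. So in either version of (ii), $\mathcal U$ is a closed $\BG$-stable subgroup of $\ker\ell$ with $d\log\mathcal U\ne0$.

Since $\Phi$ is \'etale, $\Omega^1_\CM\cong\Phi^*\CO_{\BP^1}(-2)\cong\omega^2$. This isomorphism is equivariant up to a character of $\BG$. It preserves bounded sections, because a unit on an open disc is bounded. So we may view $d\log$ as a map $(E^0)^\times\to M_2[1/p]$ with bounded image. For $k=2$, the operator $\CB$ is $d$.

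Let $x\in\ker\ell$. Then $\log x\in H(0)$, and $(\sT-p-1)\log x=-p\,\ell(x)=0$. So $d\log x$ lies in $M_{2,p+1}[1/p]$. By \eqref{Q} it is killed by the line $Q$. By Theorem \ref{thm:irr}, the annihilator of $Q$ is a simple module. Hence $d\log\mathcal U$ and $d\log(\ker\ell)$ have the same $L$-span. Both are finitely generated by Theorem \ref{thm:fg}, so their quotient is killed by a power of $p$.

Finally, the kernel of $d\log$ is $\BW^\times$. On it we have $\ell(c)=\frac{p+1}{p}\log(c/c^\sigma)$, so $\BZ_p^\times$ has finite index in $\BW^\times\cap\ker\ell$. This proves (ii).
\end{proof}

\section{From Morava $E$-theory to quaternionic automorphic forms}\label{sec:quat}

Let $\CX_N$ be the profinite set of isomorphism classes of triples $x=(C,Z,\iota)$ in Construction \ref{cstr:beta}. The group $\BG$ acts on it with finitely many orbits. By the theory of Deuring and Eichler, $\CX_N$ is an adelic double coset space for the quaternion algebra ramified at $p$ and $\infty$, with infinite level at $p$. The continuous functions $\mathcal C^0(\CX_N,L)$ are the $p$-adic quaternionic forms proposed by Serre \cite{Serre}. Howe related their Hecke eigensystems to those of $p$-adic modular forms, by an evaluation map closely related to the one below \cite{Howe}.

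For a prime $m\nmid Np$, the Hecke operator on this space is
\[
(T_mF)(x)=\frac1m\sum_HF(x/H).
\]
Here $H$ runs over the subgroups of $C$ of order $m$, and $x/H$ is obtained by transporting $Z$ and $\iota$ to $C/H$.

\begin{thm}\label{thm:quat}
Let $p$ be any prime.
\begin{enumerate}[\rm(i)]
\item The $\Pi_{k,a}$, for $k\ge1$ and $a\in\CO$, are pairwise non-isomorphic, infinite-dimensional, admissible unitary Banach representations of $D^\times/p^\BZ$. If $a^2\ne(p+1)^2p^{k-2}$, then $\Pi_{k,a}$ is absolutely topologically irreducible.
\item Let $f=\sum a_nq^n$ be a normalized cuspidal eigenform over $\CO$, of weight $k\ge2$ and level $\Gamma_0(N)$ with $p\nmid N$. Then
\[
\xi\mapsto\big(x\mapsto\xi(\beta_xf)\big)
\]
is a closed equivariant embedding of $\Pi_{k,a_p}$ into the subspace of $\mathcal C^0(\CX_N,L)$ on which $T_m=a_m$ for all primes $m\nmid Np$.
\end{enumerate}
\end{thm}

\begin{proof}
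Duality is an anti-equivalence between admissible Banach representations of $\BG$ and finitely generated $\CO\lb\BG\rb[1/p]$-modules \cite{ST}. The central character determines $k$. So (i) follows from Theorems \ref{thm:fg} and \ref{thm:irr}.

For (ii), the assignment $x\mapsto\beta_xf$ is a nonzero continuous equivariant map $\CX_N\to M_{k,a_p}$. An isogeny of degree $m$ induces an isomorphism of formal groups and of their deformations. So the modular definition of $T_m$ reads $\beta_x(T_mf)=\frac1m\sum_H\beta_{x/H}f$. Thus the stated map is nonzero and equivariant, and it lands in the eigenspace. Deligne's bound \cite{Deligne} gives
\[
|a_p|^2\le4p^{k-1}<(p+1)^2p^{k-2},
\]
so $\Pi_{k,a_p}$ is irreducible and the map is injective. Its image is closed, because both representations are admissible.
\end{proof}

\begin{ex}
Take $f=\Delta$. At every prime, $\Delta$ generates the $\tau(p)$-eigenspace of $T$ on $\pi_{24}E[1/p]$. At $p=5$, for instance, every solution of $Tx=4830\,x$ in $\pi_{24}E$ has a nonzero multiple that is a limit of linear combinations of $\BG$-conjugates of $\Delta$.
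\end{ex}

\begin{rmk}\label{rmk:LSW}
Let $k=2$. By \eqref{la} and Serre duality, $\Pi_{2,a}^{\rm la}$ is $H^1_c(\CM,\CO_\CM)/(\sT-a)$, up to a twist. For $a\ne\pm(p+1)$, this is the representation that Li, Su, and Wu attach to the spherical representation of $\mathrm{PGL}_2(\BQ_p)$ with Hecke eigenvalue $a$. They show that it gives the locally analytic vectors in the corresponding eigenspaces of the completed cohomology of Shimura curves \cite[Theorem 1.1]{LSW}. So $\Pi_{2,a}$ is an irreducible admissible completion of their representation, with no hypothesis of global origin. The rank 4 in Theorem \ref{thm:fg} agrees with the multiplicity that Hu and Wang find for generic mod $p$ Jacquet--Langlands representations \cite{HW}.

We do not prove that the embedding in Theorem \ref{thm:quat}(ii) is onto for a newform, or that $\Pi_{k,a}$ is isomorphic to the Banach representation given by Scholze's functor.
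\end{rmk}

\end{document}
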